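\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}
\allowdisplaybreaks

\begin{document}
\title{The dual cascade of weak turbulence\\ for the cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the dual cascade for the defocusing cubic Schr\"odinger equation on a large three-dimensional torus, with no forcing, damping or noise. The data are Gaussian, with a spectrum made of thin spherical bands. Over arbitrarily many kinetic times, the mass collects at the lowest available frequency, while the excess energy moves to frequencies of size $t^{1/4}$ with a universal self-similar spectrum. The starting point is an arithmetic condition which delays the blow-up of the kinetic wave equation for as long as one wishes. It also allows us to continue the kinetic limit beyond blow-up, for ensembles approximating any isotropic spectrum.
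\end{abstract}

{\bf Keywords:} wave (weak) turbulence, nonlinear Schr\"odinger, energy cascade, condensation, wave kinetic equations

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Weak turbulence and the dual cascade}

The cubic Schr\"odinger equation conserves mass and energy. Weak turbulence theory predicts that, in a weakly nonlinear random wave field, these two quantities separate. The mass drifts to low frequencies, where it condenses, and the energy is carried to high frequencies by a self-similar front. This \emph{dual cascade} is one of the basic predictions of the theory \cite{ZLF,DNPZ,Naz}. We prove it here for the Schr\"odinger equation itself, for a class of Gaussian data.

The kinetic wave equation is known to describe the Schr\"odinger equation as long as its solution is smooth \cite{DH}. The cascade, on the other hand, is known for measure-valued solutions of the kinetic equation as $t\to\infty$, and large classes of smooth solutions blow up in finite time \cite{EV}. We bridge this gap by constructing smooth solutions which live long enough to go through the cascade.

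\subsection{The kinetic wave equation and its derivation}

Fix $\gamma\in(0,1)$, and set $\alpha=L^{-\gamma}$ and $T_{\rm kin}=1/(2\alpha^2)$. On the torus $[0,L]^3$, consider
\begin{equation}\label{NLS}
\Big(i\partial_t-\frac{1}{2\pi}\Delta\Big)u+\alpha|u|^2u=0,\qquad
u(t,x)=L^{-3/2}\sum_{k\in L^{-1}\mathbb{Z}^3}\widehat u(t,k)e^{2\pi ik\cdot x},
\end{equation}
with data $\widehat u(0,k)=\sqrt{f_\ini(k)}\,\mathfrak g_k$. Here $f_\ini\ge0$ is a Schwartz function and the $\mathfrak g_k$ are independent standard complex Gaussians. The equation is defocusing, and its smooth solutions are global \cite{Bou}. The \emph{empirical spectrum} at kinetic time $t$ is the random measure
$$
\mu^L_t=L^{-3}\sum_k|\widehat u(tT_{\rm kin},k)|^2\,\delta_k .
$$
The associated kinetic wave equation is
\begin{equation}\label{KWE}
\partial_tf=\mathcal Q[f],\qquad f(0)=f_\ini,
\end{equation}
where, with $f_i=f(p_i)$,
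\begin{multline*}
\mathcal Q[f](p)=\iiint\delta(p+p_1-p_2-p_3)\,\delta(|p|^2+|p_1|^2-|p_2|^2-|p_3|^2)\\
\times[f_2f_3(f+f_1)-ff_1(f_2+f_3)]\,dp_1\,dp_2\,dp_3 .
\end{multline*}
Let $L^\infty_s$ be the space of continuous functions for which $\langle p\rangle^sf$ is bounded. We rely on two theorems.

\begin{theorem}[Germain--Ionescu--Tran \cite{GIT}]\label{thmGIT}
Let $s>2$. The trilinear operators composing $\mathcal Q$ are bounded on $L^\infty_s$. Data of norm at most $R$ have a unique solution in $L^\infty_s$ on a time interval of length $c_sR^{-2}$. The flow is continuous and preserves non-negativity.
\end{theorem}

\begin{theorem}[Deng--Hani {\cite[Theorem 1.1]{DH}}]\label{thmDH}
Let $f_\ini\geq0$ be a Schwartz function, and let $T$ be smaller than the lifespan of the solution $f$ of \eqref{KWE}. Then
$$
\lim_{L\to\infty}\ \sup_{0\le t\le T}\ \sup_k\ \big|\E|\widehat u(tT_{\rm kin},k)|^2-f(t,k)\big|=0 .
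$$
\end{theorem}

In \cite{DH} the expectation is taken on an event whose complement has probability smaller than any power of $L^{-1}$. This makes no difference, since $|\widehat u|^2$ is bounded by the conserved mass, whose second moment is $O(L^6)$.

\subsection{The initial spectra}

Given $h>0$ and $0<a<1$, let $\omega_j=(j+a)h$ for $j\geq0$. Let $\sigma_j$ be the uniform probability measure on the sphere $|p|^2=\omega_j$.

\begin{assumption}\label{A}
The measure $\mu_\ini=\sum_jg_j^\ini\sigma_j$ is a finite sum with $g_j^\ini\ge0$, and two consecutive coefficients are positive.
\end{assumption}

The essential point is that the progression $\omega_0+h\mathbb Z$ misses zero. Any two spheres $|p|^2=\omega'$ and $|p|^2=\omega''>\omega'$ qualify, unless $\omega'/(\omega''-\omega')$ is an integer. Letting $h\to0$ shows that such measures are weakly dense among all finite isotropic spectra. The mass, the excess energy and the front are
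$$
M=\sum_jg_j^\ini,\qquad E=\sum_j(\omega_j-\omega_0)g_j^\ini,\qquad k_*(t)=\Big(\frac{MEt}{2}\Big)^{1/4}.
$$
For small $\eps>0$, we choose a radial function $0\le f^\eps_\ini\in C_c^\infty(\R^3)$ which is supported in the bands $||p|^2-\omega_j|\le\eps$ and gives mass $g_j^\ini$ to the $j$-th band. We write $\mu^{L,\eps}_t$ for the corresponding empirical spectrum.

\subsection{Rigorous results on cascades and related models}

Transfer of energy to high frequencies for the cubic Schr\"odinger equation on $\mathbb T^2$ was proved by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, and quantified in \cite{GK}. Infinite cascades were constructed on $\R\times\mathbb T^d$ in \cite{HPTV}, and recently on $\mathbb T^2$ in \cite{Chen}. These works build particular orbits. They do not describe typical solutions of a random ensemble, or the spectrum that such solutions develop.

The isotropic kinetic equation was studied in depth by Escobedo and Vel\'azquez \cite{EV}. They constructed global measure-valued solutions, including solutions carried by a progression of spheres. They proved that the mass converges to a single sphere or to the origin, and conjectured that the energy escapes self-similarly. Kierkels and Vel\'azquez \cite{KV} constructed self-similar solutions of the quadratic equation expected to govern this regime. Dolce and Grande \cite{DG} obtained bounds on the rate of convergence of discrete solutions, and Staffilani and Tran \cite{ST} proved transfer of energy for general dispersion relations. Theorem \ref{thmDH} does not apply to measure-valued solutions. To our knowledge, none of these long-time phenomena had been established for \eqref{NLS}.

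We borrow the symmetrized weak formulation and its monotonicity for convex test functions from \cite{EV}, and the quadratic equation from \cite{EV,KV}. Obtaining asymptotics from rescaling and the uniqueness of a source solution is a classical strategy, see \cite{KaV}. The contraction argument of Section \ref{secrig} combines Kato's inequality, Doeblin's condition and a commutator estimate as in \cite{DL}. The condensation argument in Section \ref{secproofs} is in the spirit of Lu \cite{Lu}.

\section{Main results}

Our first theorem describes the mean spectrum of \eqref{NLS} for all kinetic times.

\begin{theorem}\label{main}
There is a universal positive radial function $\Psi$ on $\R^3\setminus\{0\}$, with finite moments of all orders and
$$
\int|p|^2\Psi\,dp=1,\qquad 0<\lim_{p\to0}|p|^2\Psi(p)<\infty,
$$
such that the following holds. For each $\mu_\ini$ satisfying Assumption \ref{A} there are measures $\mu_t=\sum_jg_j(t)\sigma_j$, $t\ge0$, of mass $M$, with two properties.

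(i) For every $T<\infty$ and every continuous $\psi$ with $|\psi|\lesssim\langle p\rangle^2$,
$$
\lim_{\eps\to0}\ \limsup_{L\to\infty}\ \sup_{0\le t\le T}\Big|\E\int\psi\,d\mu^{L,\eps}_t-\int\psi\,d\mu_t\Big|=0 .
$$
(ii) For every continuous $\psi$ of polynomial growth,
\begin{equation}\label{ss}
\lim_{t\to\infty}\frac{k_*(t)^2}{E}\int_{|p|^2>\omega_0}\psi\Big(\frac{p}{k_*(t)}\Big)\,d\mu_t=\int\psi\,\Psi\,dp .
\end{equation}
\end{theorem}

Thus all the mass, up to a remainder of exact order $t^{-1/2}$, goes to the lowest sphere. The excess energy is distributed according to the spectrum $Ek_*^{-5}\Psi(p/k_*)$. The cascade also takes place for typical individual solutions.

\begin{theorem}\label{typical}
For every $\eta\in(0,1)$ there is $K=K(\eta)$ with the following property. Let $\mu_\ini$ satisfy Assumption \ref{A}. Take $t$ large enough, then $\eps$ small enough, then $L$ large enough. With probability at least $1-\eta$,
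$$
\mu^{L,\eps}_t\Big(\big||p|^2-\omega_0\big|>\frac{\omega_0}{2}\Big)\le\frac{KE}{k_*(t)^2}
\quad\text{and}\quad
\int_{k_*/K\le|p|\le Kk_*}|p|^2\,d\mu^{L,\eps}_t\ge(1-\eta)E .
$$
In particular, for $s>1$ the $\dot H^s$ norm of $u$ has grown by a factor at least $c\,t^{(s-1)/4}$, with $c=c(s,\eta,\mu_\ini)>0$.
\end{theorem}

Our third theorem starts from an arbitrary isotropic spectrum and goes past the blow-up time. Weak solutions are meant in the sense of \cite{EV}, which is recalled in Section \ref{seciso}.

\begin{theorem}\label{beyond}
Let $f_\ini\ge0$ be a nonzero radial Schwartz function. There are radial spectra $0\le f_\ini^n\in C_c^\infty$, sizes $L_n\to\infty$ and a global weak solution $\bar\mu_t$ of \eqref{KWE} with data $f_\ini$, such that the mean empirical spectra converge narrowly to $\bar\mu_t$ for every $t\ge0$. The measure $\bar\mu_t$ coincides with the smooth solution during the lifespan of the latter. If $f_\ini(0)>0$, a condensate forms in finite time, and $\bar\mu_t(\{0\})\to\int f_\ini$ as $t\to\infty$.
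\end{theorem}

These theorems are deduced from two propositions on the kinetic equation.

\begin{proposition}\label{life}
Let $\dd_0=h\min(a,1-a)$ and $\eps<\dd_0/2$. The solution $f^\eps$ of \eqref{KWE} with data $f^\eps_\ini$ exists, and remains in the Schwartz class, at least up to the time
$$
T_\eps=\frac{\dd_0}{8M^2}\log\frac{\dd_0}{2\eps}.
$$
There is a global weak solution $\mu_t=\sum_jg_j(t)\sigma_j$ with data $\mu_\ini$ such that $\int\psi f^\eps(t)\,dp\to\int\psi\,d\mu_t$ as $\eps\to0$, locally uniformly in $t\ge0$, for all continuous $\psi$ of polynomial growth.
\end{proposition}

\begin{proposition}\label{asym}
There is a function $\Psi$ as in Theorem \ref{main} such that each of these solutions $\mu_t$ satisfies \eqref{ss}.
\end{proposition}

The propositions are proved in Sections \ref{seclife} and \ref{secasym}, and the theorems in Section \ref{secproofs}. We add a few comments.

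\begin{remark}
Take two bands at $|p|^2=1+a$ and $|p|^2=2+a$, with $a$ small. The data have frequencies between $1$ and $2$. Nearly all the mass ends up at frequency $\sqrt a$, and all but a fraction $O(a)$ of the energy goes to arbitrarily high frequencies.
\end{remark}

\begin{remark}
Behind the front, the limiting spectrum follows the Rayleigh--Jeans law $|p|^{-2}$, with a temperature proportional to $t^{-3/4}$. The Kolmogorov--Zakharov law $|p|^{-3}$ does not appear in this unforced problem.
\end{remark}

\begin{remark}
Exact isotropy is not needed in Theorem \ref{typical}. By the continuity of the flow in Theorem \ref{thmGIT}, its proof applies to all non-negative Schwartz spectra in a neighborhood of $f^\eps_\ini$ in $L^\infty_6$.
\end{remark}

\begin{remark}
The results have the following limitations. The bands must become thinner as the time grows, and $L\to\infty$ is taken first, with no explicit rate. In Theorem \ref{beyond} the initial spectra converge only weakly, and we do not claim that $\bar\mu_t$ is unique. The behavior of \eqref{NLS} after the kinetic blow-up time, for one fixed smooth spectrum, is not addressed.
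\end{remark}

\section{Proof of Proposition \ref{life}: long-lived solutions}\label{seclife}

\subsection{The isotropic equation}\label{seciso}

For radial $f$ we use the variable $x=|p|^2$ and the measure $F=2\pi f\,dx$. Then $g=\sqrt x\,F$ is the image of $f\,dp$ under $p\mapsto|p|^2$. Integrating out the angles gives (see \cite{EV})
\begin{equation}\label{iso}
\mathcal Q[f](x)=\pi^2\iint\frac{w}{\sqrt x}\,[f_2f_3(f+f_1)-ff_1(f_2+f_3)]\,dx_2\,dx_3,
\end{equation}
where $x+x_1=x_2+x_3$ and $w=\min(x,x_1,x_2,x_3)_+^{1/2}$. Hence
\begin{equation}\label{weak}
\begin{aligned}
\frac{d}{dt}\int\varphi\,dg&=\frac14\iiint w\,[\varphi(x)+\varphi(x_1)-\varphi(x_2)-\varphi(x_3)]\,dF(x_1)\,dF(x_2)\,dF(x_3)\\
&=\frac1{12}\iiint\frac{\mathcal G_\varphi(x,y,z)}{\sqrt{xyz}}\,dg(x)\,dg(y)\,dg(z).
\end{aligned}
\end{equation}
The symmetric function $\mathcal G_\varphi$ is obtained by letting each of the three variables play the role of $x_1$. For $x\le y\le z$, it is
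\begin{equation}\label{G}
\begin{aligned}
\mathcal G_\varphi={}&\sqrt x\,[\varphi(z+y-x)+\varphi(z-y+x)-2\varphi(z)]\\
&+\sqrt{(x+y-z)_+}\,[\varphi(z)+\varphi(x+y-z)-\varphi(x)-\varphi(y)].
\end{aligned}
\end{equation}
Both terms are non-negative if $\varphi$ is convex. The second bracket is at most $(z-x)(z-y)\sup|\varphi''|$ in size, and it only occurs when $z\le x+y$. Therefore
\begin{equation}\label{Gbound}
|\mathcal G_\varphi|\le2\sqrt x\,y^2\sup_{[0,2z]}|\varphi''| .
\end{equation}
If $\varphi$ and its first two derivatives are bounded, the last kernel in \eqref{weak} extends to a bounded continuous function on $[0,\infty)^3$. A \emph{weak solution} is a narrowly continuous family of finite radial measures whose images $g_t$ on $[0,\infty)$ satisfy \eqref{weak}, in its second form, for all such $\varphi$.

Let $\mathcal M_k=\int x^k\,dg$. For solutions with finite moments, $\mathcal M_0$ and $\mathcal M_1$ are conserved. For $k\ge3$, \eqref{Gbound} and $y^2z^{k-2}\le y^{3/2}z^{k-3/2}$ give $\mathcal M_k'\le C_k\mathcal M_0\mathcal M_1\mathcal M_{k-2}$. By induction,
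\begin{equation}\label{mom}
\mathcal M_k(t)\lesssim_k(1+t)^{(k-1)/2}\qquad\text{for odd }k,
\end{equation}
with constants depending only on the initial moments.

\subsection{The lifespan and the limit of thin bands}

\begin{proof}[Proof of Proposition \ref{life}]
\step{Step 1: a continuation criterion.} The local solution is non-negative, and it is radial by uniqueness. Let $N=\int dF$. Since $w\le\sqrt x$,
\begin{equation}\label{upper}
\partial_tf\le\pi^2\iint f_1f_2f_3\,dx_2\,dx_3+\frac14N^2f .
\end{equation}
In this integral $x\le x_2+x_3$, so a weight in $x$ can be moved to $f_2$ or to $f_3$. We bound the weighted factor in $L^\infty$ and integrate the other two. This gives, for all $s$,
$$
\|f(t)\|_{L^\infty_s}\le\|f(0)\|_{L^\infty_s}\exp\Big(C_s\int_0^tN^2\Big).
$$
By Theorem \ref{thmGIT}, the solution persists in every $L^\infty_s$ as long as $N$ is bounded. Since $\mathcal Q$ commutes with translations in $p$, the derivatives of $f$ solve linear equations which are well-posed in $L^\infty_s$. Thus $f$ remains in the Schwartz class.

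\step{Step 2: the distance to the progression.} Let $\dd(x)=\operatorname{dist}(x,\omega_0+h\mathbb Z)$ and $Z=\int\dd\,dF$. The progression is stable under $(x_1,x_2,x_3)\mapsto x_2+x_3-x_1$, so
$$
\dd(x_2+x_3-x_1)\le\dd(x_1)+\dd(x_2)+\dd(x_3).
$$
Together with \eqref{upper}, this yields $Z'\le N^2Z$. On the other hand $\dd(0)=\dd_0$, so $\dd\ge\dd_0/2$ on $[0,\dd_0/2]$. We use $Z$ on this interval and the conserved mass on its complement:
$$
N\le N_0+\frac{2Z}{\dd_0},\qquad N_0=M\sqrt{2/\dd_0}.
$$
Initially $Z\le\eps N_0$. As long as $Z\le\dd_0N_0/2$, we have
\begin{equation}\label{boot}
N\le2N_0,\qquad Z\le\eps N_0\,e^{4N_0^2t}.
\end{equation}
By continuity, \eqref{boot} holds up to $T_\eps$, and Step 1 gives the lifespan.

\step{Step 3: the limit $\eps\to0$.} Fix $T$. By \eqref{mom} and \eqref{boot}, the measures $F^\eps_t$, $t\le T$, are bounded, have bounded moments, and concentrate on $\{\omega_j\}$. For $\varphi\in C_c([0,\infty))$ the first integrand in \eqref{weak} is bounded and continuous. This gives equicontinuity in time and allows us to pass to the limit. Any limit point has the form $F_t=\sum_jn_j(t)\delta_{\omega_j}$, where
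\begin{equation}\label{lat}
\dot n_j=\frac14\sum_{\substack{i,k,l\ge0\\ j+i=k+l}}\frac{w}{\sqrt{\omega_j}}\,[n_kn_l(n_j+n_i)-n_jn_i(n_k+n_l)],\qquad w=\sqrt{\omega_{\min(i,j,k,l)}} .
\end{equation}
The right-hand side is a bounded cubic map on $\ell^1$, so the limit is unique. We set $g_j=\sqrt{\omega_j}\,n_j$. The moment bounds give the convergence for $\psi$ of polynomial growth. They also show that the limit satisfies \eqref{weak}, \eqref{mom} and the conservation laws.
\end{proof}

\section{Proof of Proposition \ref{asym}: the self-similar regime}\label{secasym}

The symmetry $f\mapsto hf(t,\sqrt h\,p)$ leaves \eqref{ss} invariant, so we take $h=1$. Constants may depend on $\mu_\ini$. Set
$$
c_j=\omega_j^{-1/2},\qquad m=\sum_{j\ge1}g_j=M-g_0,\qquad N_+=\sum_{j\ge1}n_j,\qquad N_K=\sum_{K\le j<2K}n_j .
$$
For $j\ge1$, we isolate in \eqref{lat} the monomials containing $n_0$. Quartets with two zero indices contribute nothing, and we find
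\begin{equation}\label{split}
\dot n_j=\frac{g_0}{2}\,c_jR_j[n]+\mathcal R_j,
\end{equation}
where
$$
R_j[n]=\frac12\sum_{i=1}^{j-1}n_in_{j-i}+\sum_{i\ge1}n_in_{i+j}-n_j\Big(2\sum_{i=1}^{j-1}n_i+n_j\Big).
$$
The remainder is cubic in $(n_i)_{i\ge1}$. Since $w$ is the smallest of the four square roots,
\begin{equation}\label{rem}
\mathcal R_j\ge-\frac12N_+^2n_j,\qquad\sum_{j\ge1}\sqrt{\omega_j}\,|\mathcal R_j|\le mN_+^2 .
\end{equation}
If $\varphi_0=0$, then
\begin{equation}\label{Rweak}
\sum_{j\ge1}\varphi_jR_j[n]=\frac12\sum_{i,k\ge1}n_in_k\,[\varphi_{i+k}+\varphi_{|i-k|}-2\varphi_{\max(i,k)}].
\end{equation}

We first show that $\mathcal R$ is a perturbation which is integrable in time. We then build a convex lower barrier which keeps a fixed amount of energy. Finally we show that such a barrier determines the rescaled limit.

\subsection{Decay of the mass outside the lowest sphere}

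\begin{lemma}\label{decay}
For $t>0$, $n_0(t)$ and $n_1(t)$ are positive. The function $m$ is non-increasing, and for $t,K\ge1$,
$$
m(t)\lesssim t^{-1/2},\qquad\int_t^\infty N_K^2\lesssim t^{-1/2},\qquad\int_1^\infty N_+^2<\infty .
$$
\end{lemma}

\begin{proof}
By \eqref{lat}, $\dot n_j\ge-Cn_j+\frac14n_{j+1}^2n_{j+2}$. Positivity follows from Assumption \ref{A} by downward induction.

Apply \eqref{weak} to the convex function $e^{-(x-\omega_0)/K}$. We see that $\sum_je^{-j/K}g_j$ is non-decreasing. Letting $K\to0$ shows that so is $g_0$. For $K\ge1$, we keep only the triples with one index equal to $0$ and two in $[K,2K)$, which gives
$$
\frac{d}{dt}\sum_je^{-j/K}g_j\gtrsim g_0N_K^2 .
$$
The sum lies between $M-m(t)$ and $M$. Hence $\int_t^\infty N_K^2\lesssim m(t)$ for $t\ge1$.

With $K$ running over powers of $2$, we have $m\lesssim\sum_{K\le\sqrt t}\sqrt K\,N_K+E/\sqrt t$ at all times. Averaging over $[t,2t]$,
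$$
m(2t)\lesssim t^{-1/4}m(t)^{1/2}+t^{-1/2}.
$$
Thus $q(t)=\sqrt t\,m(t)$ satisfies $q(2t)\le C\sqrt{q(t)}+C$, and is bounded. Finally $N_+\le\sum_{K\le t}N_K+E/t$, so $\int_t^{2t}N_+^2\lesssim t^{-1/2}\log^2(2t)$.
\end{proof}

\subsection{A convex lower barrier}

Write $D^2b_j=b_{j+1}+b_{j-1}-2b_j$ and $\|b\|=\sum_{j\ge1}j^{3/2}|b_j|$. Let $\mathcal K$ be the closed cone of sequences $(b_j)_{j\ge1}$ with $\|b\|<\infty$ and
$$
\rho_j:=D^2b_j\ge0\quad(j\ge2),\qquad\nu_j:=jb_j-(j+1)b_{j+1}\ge0\quad(j\ge1).
$$
Its elements are non-negative and non-increasing.

\begin{lemma}\label{cone}
For data in $\mathcal K$, the system $\partial_sb_j=c_jR_j[b]$ has a global solution. It stays in $\mathcal K$ and conserves $\sum_jj\sqrt{\omega_j}\,b_j$.
\end{lemma}

\begin{proof}
The field $V_j=c_jR_j[b]$ is a bounded quadratic map for the norm $\|\cdot\|$. By \eqref{Rweak} it preserves $\sum j\sqrt{\omega_j}\,b_j$, which is equivalent to $\|b\|$ on $\mathcal K$. We shall prove that, for $b\in\mathcal K$,
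\begin{equation}\label{tangent}
jV_j-(j+1)V_{j+1}\ge-C\|b\|\nu_j,\qquad D^2V_j\ge-C\|b\|\rho_j .
\end{equation}
Then the forward Euler scheme with a small step preserves $\mathcal K$, and the lemma follows by letting the step go to zero.

\step{Step 1: the first inequality.} With $e_i=ib_i=\sum_{z\ge i}\nu_z$,
$$
jR_j=\sum_{i<j}b_ie_{j-i}+\sum_{i\ge1}(b_ie_{i+j}-e_ib_{i+j})-e_j\Big(2\sum_{i<j}b_i+b_j\Big)=\sum_{z\ge1}\nu_zS_z(j),
$$
where
$$
S_z(j)=\sum_{i=1}^z(b_{j-i}-b_{j+i})\quad(z<j),\qquad S_z(j)=-\sum_{i=z-j+1}^{z+j}b_i\quad(z\ge j).
$$
For $z<j$, convexity gives $S_z(j)\ge S_z(j+1)\ge0$. For $z>j$,
$$
|S_z(j+1)|\ge|S_z(j)|+b_{z-j}\ge\Big(1+\frac1{2j}\Big)|S_z(j)|\ge\frac{c_j}{c_{j+1}}|S_z(j)| .
$$
In both cases $c_jS_z(j)\ge c_{j+1}S_z(j+1)$. The term $z=j$ is $O(\|b\|\nu_j)$.

\step{Step 2: a decomposition.} Fix $j\ge2$, and let $k\in\{j-1,j,j+1\}$. We have $b_i=\sum_{u\ge2}\rho_u(u-i)_+$. Write $b=b^-+\rho_jq+b^+$, according to whether $u<j$, $u=j$ or $u>j$, so that $q_i=(j-i)_+$.

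The terms of $R_k$ containing $q$ are $O(\|b\|\rho_j)$. Indeed, $q_{k-i}\le i+1$, $q_{k+i}=0$, $q_i\le i+k$, $q_k\le1$, and $j^2b_k\lesssim\sum_{i\le k}ib_i$.

Let $P(r)=(r^3-r)/6$ for integers $r\ge1$, and $P(r)=0$ for $r\le0$. Then $D^2P(r)=r_+$ and $P(r+1)-P(r-1)=r_+^2$. We have
$$
R_k[b^-]=\frac12\sum_{u,z<j}\rho_u\rho_zP(u+z-k).
$$
This is non-negative, non-increasing and convex in $k$, and so is $c_k$. Hence its contribution to $D^2V_j$ is non-negative.

If $B:=\sum_{u>j}\rho_u$ vanishes, we are done. Otherwise set
$$
d=B^{-1}\sum_{u>j}(u-j)\rho_u\ge1,\qquad\bar d=\lceil d\rceil,\qquad A=j+d .
$$
Then $b_i^+\ge B(A-i)$ for all $i$, with equality for $i\le j+1$.

\step{Step 3: the mixed terms.} The part of $R_k$ which is bilinear in $b^-$ and $b^+$ is
$$
\sum_ib_i^-(b^+_{k-i}+b^+_{k+i}-2b_k^+)=\sum_{z<j<u}\rho_z\rho_uP(k+z-u).
$$
Let $r=j+z-u<j$. Since $c_{j\pm1}\ge c_j(1\mp\frac1{2\omega_j})$, the second difference of $c_kP(k+z-u)$ at $k=j$ is at least $c_j(r_+-\frac{r_+^2}{2\omega_j})\ge\frac12c_jr_+$. By Jensen's inequality in $u$, the contribution to $D^2V_j$ is at least
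\begin{equation}\label{mixed}
\frac12c_jB\sum_{z<j}\rho_z(z-d)_+\ge\frac12c_jB\,b^-_{\bar d}.
\end{equation}

\step{Step 4: the terms quadratic in $b^+$.} Summing explicitly,
$$
R_k[b^+]=C_k+B^2\Big(\Pi(k)+\frac{A(A-k)}2-\frac k{12}\Big),
$$
where $C_k=\sum_{i\ge1}b_i^+b^+_{i+k}$ and $\Pi(x)=-\frac32A^2x+\frac52Ax^2-\frac{11}{12}x^3$. The sequence $C_k$ is non-negative, non-increasing and convex. Therefore
$$
D^2(cC)_j\ge c_jD^2C_j=c_j\sum_{u>j}\rho_ub^+_{u-j}\ge c_jB^2j .
$$
Let $c(x)=(x+a)^{-1/2}$. Both $c$ and $-xc$ are convex, so the last two terms in $R_k[b^+]$ contribute non-negatively. For $|x-j|\le1$, set $\vartheta=x/(x+a)\in(0,1)$ and $y=A-x\ge0$. Then
$$
\frac{(c\Pi)''}{c}=-\Big(\frac12+\frac{3\vartheta}4-\frac{\vartheta^2}{16}\Big)x+\Big(5-2\vartheta-\frac{3\vartheta^2}8\Big)y+\Big(\frac{3\vartheta}2-\frac{9\vartheta^2}8\Big)\frac{y^2}x\ge\frac{21}8y-\frac{19}{16}x .
$$
Now $D^2(c\Pi)_j$ is the average of $(c\Pi)''$ against $(1-|x-j|)_+$, and the minorant $c\,(\frac{21}8y-\frac{19}{16}x)$ is convex in $x$. Hence $D^2(c\Pi)_j\ge c_j(\frac{21}8d-\frac{19}{16}j)$. The total contribution of $R[b^+]$ is thus at least
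\begin{equation}\label{plus}
c_jB^2\Big(\frac{21}8d-\frac3{16}j\Big).
\end{equation}

\step{Step 5: the second inequality.} If $d\ge j/14$, then \eqref{plus} is non-negative. Otherwise $\bar d\le2d<j/7$. With $i=\lceil j/2\rceil$, the condition $\nu\ge0$ gives
$$
\bar d\,b_{\bar d}\ge ib_i\ge Bi(j+1-i)\ge Bj^2/4,
$$
so $b_{\bar d}\ge\frac74Bj$. As $b^+_{\bar d}\le Bj$, we get $b^-_{\bar d}\ge\frac34Bj-j\rho_j$. Since $Bj\le b_1\le\|b\|$, the term \eqref{mixed} is at least $\frac38c_jB^2j-\|b\|\rho_j$. This compensates \eqref{plus} and proves \eqref{tangent}.
\end{proof}

For $t\ge1$, define
$$
\kappa(t)=\exp\Big(-\frac12\int_1^tN_+^2\Big),\qquad s(t)=\frac12\int_1^t\kappa g_0 .
$$
By Lemma \ref{decay}, $\kappa$ decreases to some $\kappa_\infty>0$. Let $b$ be the solution in Lemma \ref{cone} with data $(n_1(1),0,0,\dots)\in\mathcal K$.

\begin{lemma}\label{barrier}
For all $t\ge1$ and $j\ge1$, $n_j(t)\ge\kappa_\infty b_j(s(t))$.
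\end{lemma}

\begin{proof}
By \eqref{split} and \eqref{rem}, $\tilde n=n/\kappa$ satisfies $\partial_s\tilde n_j\ge c_jR_j[\tilde n]$. With $v=\tilde n-b$,
\begin{multline*}
R_j[\tilde n]-R_j[b]=\sum_{i<j}v_i(b_{j-i}+b_{j+i}-2b_j)+\sum_{i\ge j}v_ib_{i+j}+\sum_ib_iv_{i+j}\\
+\frac12\sum_{i<j}v_iv_{j-i}+\sum_iv_iv_{i+j}-v_j\Big(2\sum_{i<j}\tilde n_i+\tilde n_j+b_j\Big).
\end{multline*}
The coefficients in the first sum are non-negative by convexity, and the last term is non-negative where $v_j<0$. Hence the negative part of $v$ satisfies
$$
\partial_s\|v_-\|_{\ell^1}\lesssim(\|b\|_{\ell^1}+\|\tilde n\|_{\ell^1})\|v_-\|_{\ell^1}.
$$
It vanishes initially, hence for all times.
\end{proof}

\subsection{Rigidity for the limit equation}\label{secrig}

Let $D_y^2\varphi(x)=\varphi(x+y)+\varphi(x-y)-2\varphi(x)$. We write $\iint^*$ for the integral over $0<y\le x$, with the diagonal given weight $\frac12$. A \emph{source solution} of energy $\mathcal E>0$ is a vaguely continuous family $(F_\tau)_{\tau>0}$ of non-negative measures on $(0,\infty)$ such that, for $\varphi\in C_c^\infty(0,\infty)$,
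\begin{gather}
\frac d{d\tau}\int\varphi\sqrt x\,dF_\tau=\mathcal B_\varphi[F_\tau]:=\iint^*D_y^2\varphi(x)\,F_\tau(dx)F_\tau(dy),\label{Q}\\
\int x^{3/2}dF_\tau=\mathcal E,\qquad\int x^{1/2}dF_\tau\le C\tau^{-1/2},\qquad\int x^{7/2}dF_\tau\le C\tau .\label{Qb}
\end{gather}
We call it \emph{convex} if $F_\tau=G(\tau,x)\,dx$, with $G$ convex and $xG$ non-increasing in $x$.

The kernel $(xy)^{-1/2}D_y^2\varphi(x)$ is bounded, continuous, and vanishes at $y=0$. Hence $\mathcal B_\varphi$ is continuous under vague convergence with the bounds \eqref{Qb}. By Arzel\`a--Ascoli, the source solutions with given $\mathcal E$ and $C$ form a compact set. For convex ones, the convergence is locally uniform in $x$.

There are two scalings. The map $G\mapsto\ell^{5/2}G(\ell^2\tau,\ell x)$ preserves $\mathcal E$ and $C$. The map $G\mapsto G^\ell:=\ell^{1/2}G(\tau,\ell x)$ multiplies the energy by $\ell^{-2}$.

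\begin{lemma}\label{order}
Let $F$ be a source solution, and let $G$ be a convex source solution whose energy does not exceed that of $F$. Assume that either

(a) $F$ is convex, or

(b) $F\ge G^{1/\ell}$ for some $\ell\in[\frac45,1]$.

Then $F\ge G$.
\end{lemma}

\begin{proof}
\step{Step 1: positivity of $G$.} We claim that, for each $X>0$,
\begin{equation}\label{pos}
\inf_{\tau>0}\tau^{5/4}G(\tau,X\sqrt\tau)>0 .
\end{equation}
Otherwise, scaling and compactness give a convex source solution $\bar G$ such that $\bar G(1,\cdot)$ is positive exactly on a bounded interval $(0,X_0)$. Take a nonzero $\varphi\ge0$ supported in $(X_0,2X_0)$. The non-negative function $\tau\mapsto\int\varphi\sqrt x\,\bar G\,dx$ vanishes at $\tau=1$. Its derivative there is $\frac12\iint\varphi(x+y)\bar G(1,x)\bar G(1,y)\,dx\,dy>0$, a contradiction.

\step{Step 2: a Markov equation for the difference.} Let $H=F-G$. Set $U=V=(F+G)/2$ in case (a), and $(U,V)=(F,G)$ in case (b). In both cases $V$ is a convex function, $V\ge G/2$, and $F\otimes F-G\otimes G=H\otimes U+V\otimes H$.

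Consider the finite signed measure $\nu=x^{3/2}H$. Taking $\varphi=x\psi$ in \eqref{Q}, we get
\begin{equation}\label{markov}
\frac d{d\tau}\int\psi\,d\nu=\int\mathcal L\psi\,d\nu,\qquad\mathcal L\psi(x)=\int(\psi(z)-\psi(x))\,J(x,dz).
\end{equation}
Here $J(x,dz)=x^{-3/2}z\,(U_x(dz)+v(x,z)\,dz)$. The measure $U_x$ is the sum of the images of $U|_{(0,x]}$ under $y\mapsto x\pm y$, with weight $\frac12$ at $y=x$, and
$$
v(x,z)=V(z+x)-2V(z)\mathbf 1_{z>x}+V(z-x)\mathbf 1_{z>2x}.
$$
We used that $\int\varphi(z)v(x,z)\,dz=\int_x^\infty V(x')D_x^2\varphi(x')\,dx'$, which vanishes for $\varphi(z)=z$.

We claim that $J\ge0$. This is clear for $z<x$, and follows from the convexity of $V$ for $z>2x$. For $x<z<2x$, put $y=z-x<z/2$. We need the density of $U$ at $y$ to be at least $2V(z)-V(2z-y)$. In case (a) this is again convexity. In case (b), we normalize $z=1$ and set $\theta=(1-y)/(\frac54-y)$, so that $\theta\ge\frac12$ and $y\theta\le\frac13$. By convexity,
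$$
2G(1)\le2\theta\,G(\tfrac34)+2(1-\theta)G(2-y)\le2\theta\,G(\tfrac34)+G(2-y).
$$
Since $xG$ is non-increasing, $y/\ell\le\frac34$ and $\sqrt\ell\ge\frac89$,
$$
G^{1/\ell}(y)=\ell^{-1/2}G(y/\ell)\ge\frac{3\sqrt\ell}{4y}\,G(\tfrac34)\ge2\theta\,G(\tfrac34).
$$
This proves the claim.

Fix $0<r<\frac12$, and let $I_\tau=[r\sqrt\tau,2r\sqrt\tau]$ and $K_\tau=[3r\sqrt\tau,\sqrt\tau/r]$. For $z<x$ we have $J\ge x^{-3/2}zV(z+x)\,dz$. By \eqref{pos}, there is $c_r>0$ such that
\begin{equation}\label{doeblin}
J(x,dz)\ge\frac{c_r}\tau\,\frac{\mathbf 1_{I_\tau}(z)\,dz}{|I_\tau|}\qquad\text{for }x\in K_\tau .
\end{equation}

\step{Step 3: strict contraction.} Let $\beta(\tau)=\min(\nu_+(K_\tau),\nu_-(K_\tau))$, and let $\|\nu\|$ be the total variation. We show that, for $\tau_1<\tau_2$,
\begin{equation}\label{kato}
\|\nu_{\tau_2}\|+2c_r\int_{\tau_1}^{\tau_2}\beta(\tau)\,\frac{d\tau}\tau\le\|\nu_{\tau_1}\| .
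\end{equation}
Take $\zeta\in C_c^\infty(0,\infty)$ with $0\le\zeta\le1$, equal to $1$ near all the $I_\tau$, $\tau_1\le\tau\le\tau_2$. A superscript $\eta$ will denote convolution with an even mollifier of width $\eta$. Set $\psi=(\zeta\operatorname{sgn}\nu^\eta)^\eta$. By \eqref{markov}, for almost every $\tau$,
$$
\frac d{d\tau}\int\zeta|\nu^\eta|\,dx=\int\mathcal L\psi\,d\nu .
$$
We have $|\psi|\le\zeta^\eta$, and $\int\psi\,d\nu=\int\zeta|\nu^\eta|\to\int\zeta\,d|\nu|$. Hence $\psi\to\zeta\,d\nu/d|\nu|$ in $L^1(|\nu|)$ as $\eta\to0$. We now split $J$ at $|z-x|=\sigma$, with $\sigma$ small.

For the small jumps, $x$ and $z$ stay in a compact subset of $(0,\infty)$. The part coming from $v$ is $O(\sigma)$. For the part coming from $U$, fix $|y|\le\sigma$ and let $A(x)=x^{-3/2}(x+y)$. Then
$$
\int(\psi(x+y)-\psi(x))A\,d\nu=\int\zeta(z)\operatorname{sgn}\nu^\eta(z)\,\big[(A\nu)^\eta(z-y)-(A\nu)^\eta(z)\big]\,dz .
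$$
The derivative of the commutator $(A\nu)^\eta-A\nu^\eta$ is locally bounded in $L^1$, uniformly in $\eta$, so the commutator contributes $O(|y|)$. The rest is at most $\int A|\nu^\eta|(\zeta(z+y)-\zeta(z))\,dz=O(|y|)$. Thus the small jumps contribute at most $C\sigma+C\int_{(0,\sigma]}y\,dU$, uniformly in $\eta$. This tends to $0$ with $\sigma$, by \eqref{Qb}.

Let $J^\sigma$ be the remaining part of $J$. The measure $J^\sigma(x,dz)|\nu|(dx)$ is finite on the set where $x$ or $z$ lies in a given compact subset of $(0,\infty)$. This follows from \eqref{Qb}, and from the bound $|v(x,z)|\lesssim x$ for small $x$ and $z$ in a compact set. By \eqref{doeblin}, the two measures $\int J^\sigma(x,\cdot)\,\nu_\pm(dx)$ have a common part on $I_\tau$ of mass $c_r\beta/\tau$, which cancels in their difference. Therefore
$$
\limsup_{\eta\to0}\iint(\psi(z)-\psi(x))J^\sigma(x,dz)\,\nu(dx)\le\iint(\zeta(z)-\zeta(x))J^\sigma(x,dz)\,|\nu|(dx)-\frac{2c_r\beta}\tau .
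$$
All the upper bounds are uniform on $[\tau_1,\tau_2]$. Integrating in time, and letting $\eta\to0$ and then $\sigma\to0$, we obtain
$$
\Big[\int\zeta\,d|\nu|\Big]_{\tau_1}^{\tau_2}+2c_r\int_{\tau_1}^{\tau_2}\beta\,\frac{d\tau}\tau\le\int_{\tau_1}^{\tau_2}\iint^*D_y^2(x\zeta)(x)\;d\big(|H|\otimes U+V\otimes|H|\big)\,d\tau .
$$
Finally, let $\zeta$ increase to $1$, with $|x\zeta'|+|x^2\zeta''|\le C$. The last integrand tends to $0$ pointwise and is bounded by $Cy^2/x\le C\sqrt{xy}$. By \eqref{Qb} and dominated convergence, we get \eqref{kato}.

\step{Step 4: conclusion.} The total mass of $\nu$ is constant and non-negative. By \eqref{kato}, the mass of $\nu_-$ is non-increasing. Suppose that it equals $\beta_0>0$ at some time $\tau_2$. Then both $\nu_+$ and $\nu_-$ have mass at least $\beta_0$ for all $\tau\le\tau_2$. By \eqref{Qb}, the complement of $K_\tau$ has $|\nu|$-measure $O(r)$, uniformly in $\tau$. For small $r$ we get $\beta\ge\beta_0/2$ on $(0,\tau_2]$. This contradicts \eqref{kato} as $\tau_1\to0$, since $\|\nu\|$ is bounded.
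\end{proof}

\subsection{Convergence to the profile}

\begin{proof}[Proof of Proposition \ref{asym}]
\step{Step 1: rescaling.} For large $\lambda$, set $t=2\lambda^2\tau/(ME)$ and
$$
F_{\lambda,\tau}=\frac{\lambda^{3/2}}E\sum_{j\ge1}n_j(t)\,\delta_{j/\lambda},\qquad G_{\lambda,\tau}=\frac{\lambda^{3/2}}E\sum_{j\ge1}\kappa_\infty b_j(s(t))\,\delta_{j/\lambda}.
$$
By Lemma \ref{barrier}, $G_\lambda\le F_\lambda$. By Lemma \ref{decay} and \eqref{mom}, for $t\ge1$ and odd $k$,
$$
\int x^{1/2}dF_{\lambda,\tau}\lesssim\tau^{-1/2},\qquad\int x^{k+1/2}dF_{\lambda,\tau}\lesssim_k\tau^{(k-1)/2}.
$$
The integral of $x\sqrt{x+a/\lambda}$ equals $1$ for $F_{\lambda,\tau}$. For $G_{\lambda,\tau}$ it is a positive constant, independent of $\lambda$ and $\tau$. By \eqref{split} and \eqref{Rweak},
$$
\frac d{d\tau}\int\varphi\sqrt{x+a/\lambda}\,dF_{\lambda,\tau}=\frac{g_0}M\,\mathcal B_\varphi[F_{\lambda,\tau}]+\text{error}.
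$$
By \eqref{rem}, the $L^1$ norm of the error on $\tau\ge\tau_1>0$ is at most $C\lambda\int_{c\lambda^2}^\infty mN_+^2\,dt$. This tends to zero by Lemma \ref{decay}. The family $G_\lambda$ satisfies the same equation without error, and with coefficient $g_0\kappa/(M\kappa_\infty)$. Both coefficients tend to $1$.

Any sequence $\lambda\to\infty$ therefore has a subsequence along which $F_\lambda$ and $G_\lambda$ converge, for every $\tau>0$, to source solutions $F\ge G$. The energy of $F$ is $1$. The solution $G$ is convex, because $b$ stays in $\mathcal K$.

\step{Step 2: identification of the limit.} Choose $\ell\in[\frac45,1]$ and an integer $n$ such that $G^{\ell^n}$ has energy $1$. Applying Lemma \ref{order}(b) $n$ times gives $F\ge G^{\ell^n}$. The energies agree, so $F=G^{\ell^n}$ is convex.

By Lemma \ref{order}(a), there is only one convex source solution of energy $1$. It is then invariant under the energy-preserving scaling, so
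$$
F_\tau=\tau^{-5/4}\Phi(x/\sqrt\tau)\,dx
$$
for a function $\Phi$ which does not depend on $\mu_\ini$. The whole family $F_\lambda$ converges. The function $\Phi$ is positive by \eqref{pos}, and $\sqrt x\,\Phi$ has finite moments of all orders.

\step{Step 3: behavior near zero.} The bound on $N_K$ in Lemma \ref{decay} reads
$$
\int_{\tau_1}^{\tau_2}F_{\lambda,\tau}([x,2x))^2\,d\tau\lesssim_{\tau_1}1,\qquad\text{uniformly in }x\ge1/\lambda .
$$
Hence the non-increasing function $x\Phi$ is bounded, and it has a finite positive limit at $0$. Summing over dyadic intervals, we also get
$$
\int_{\tau_1}^{\tau_2}\int_{x<r}\sqrt{x+a/\lambda}\,dF_{\lambda,\tau}\,d\tau\lesssim\sqrt r .
$$
So the total mass $\lambda m(t)/E$ converges to $\tau^{-1/2}\int\sqrt x\,\Phi\,dx$ after integration over any compact interval in $\tau>0$. As $m$ is monotone, it converges at each $\tau$. In particular, no mass is lost at $x=0$.

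Now take $\tau=1$, that is $\lambda=k_*(t)^2$. We obtain \eqref{ss} with $\Psi(p)=\Phi(|p|^2)/(2\pi)$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{typical} and \ref{beyond}}\label{secproofs}

\begin{proof}[Proof of Theorem \ref{main}]
Part (ii) is Proposition \ref{asym}. For (i), take $\eps$ so small that $T_\eps>T$. By Proposition \ref{life}, Theorem \ref{thmDH} applies. It gives
\begin{equation}\label{conv}
\E\int\psi\,d\mu_t^{L,\eps}\longrightarrow\int\psi f^\eps(t)\,dp\qquad\text{uniformly on }[0,T],
\end{equation}
first for $\psi\in C_c(\R^3)$. To control the high frequencies, we use the conservation of the mass $\mu_t^{L,\eps}(\R^3)$ and of the Hamiltonian
$$
\mathcal H=\int|p|^2d\mu_t^{L,\eps}+\frac\alpha{4\pi L^3}\int|u(tT_{\rm kin},x)|^4\,dx .
$$
At $t=0$ the last term has expectation $O(\alpha)$. By the law of large numbers, the mass and $\mathcal H$ converge in $L^1(\mathbb P)$ to $M$ and to $\int|p|^2f_\ini^\eps$. Both limits are conserved by \eqref{KWE}. Since the quartic term is non-negative, we find, for any cutoff $\chi\in C_c$ with $0\le\chi\le1$,
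$$
\E\int\langle p\rangle^2(1-\chi)\,d\mu_t^{L,\eps}\le\int\langle p\rangle^2(1-\chi)f^\eps(t)\,dp+o(1),
$$
uniformly on $[0,T]$. Thus \eqref{conv} holds for all continuous $\psi$ with $|\psi|\lesssim\langle p\rangle^2$. It remains to let $\eps\to0$, using Proposition \ref{life}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typical}]
Throughout, $t$, $\eps$ and $L$ are chosen in the stated order. Take a continuous $0\le\psi\le1$ which vanishes on the lowest sphere and equals $1$ where $||p|^2-\omega_0|\ge\omega_0/2$. By Theorem \ref{main}, $\E\int\psi\,d\mu^{L,\eps}_t\le2Ek_*^{-2}\int\Psi$. By Markov's inequality, the first bound fails with probability at most $\eta/4$ if $K\ge8\eta^{-1}\int\Psi$.

The kinetic energy $\int|p|^2d\mu_t^{L,\eps}$ is at most $\mathcal H$, and the two have the same limiting expectation by \eqref{conv}. So their difference tends to $0$ in $L^1(\mathbb P)$. Consequently, with probability at least $1-\eta/4$,
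$$
\int(|p|^2-\omega_0)\,d\mu_t^{L,\eps}\ge(1-\eta/2)E .
$$
Take a continuous $0\le\chi\le1$ which equals $1$ outside $\{1/K\le|p|\le K\}$ and vanishes on $\{2/K\le|p|\le K/2\}$. For $K=K(\eta)$ large, $\int|p|^2\chi\Psi\le\eta^2/8$. By Theorem \ref{main},
$$
\E\int(|p|^2-\omega_0)_+\,\chi(p/k_*)\,d\mu_t^{L,\eps}\le\eta^2E/4 .
$$
This integral therefore exceeds $\eta E/2$ with probability at most $\eta/2$. Subtracting gives the second bound.

On this event, $\int|p|^{2s}d\mu_t^{L,\eps}\ge(1-\eta)E(k_*/K)^{2s-2}$. At $t=0$ the same integral is bounded by a constant times the mass. Since the mass converges to $M$, the growth of the $\dot H^s$ norm follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{beyond}]
\step{Step 1: compactness.} Take $a=\frac12$, and let $\mu_t^h$ be the solution of Proposition \ref{life} with data $n_j(0)=2\pi hf_\ini(\omega_j)\mathbf 1_{\omega_j\le1/h}$. These data satisfy Assumption \ref{A} for small $h$, and converge to $f_\ini\,dp$ as $h\to0$. Their masses and energies are bounded, and the last kernel in \eqref{weak} is bounded and continuous. So, along a sequence $h_n\to0$, $\mu_t^{h_n}$ converges narrowly and locally uniformly in $t$ to a global weak solution $\bar\mu_t$.

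By Theorem \ref{main}(i), we can choose $\eps_n$ and then $L_n$ so that the mean empirical spectrum is within $1/n$ of $\mu^{h_n}_t$ for $t\le n$, in a metric for narrow convergence. This proves the convergence.

\step{Step 2: agreement with the smooth solution.} Let $f$ be smooth on $[0,T]$. The sum in \eqref{lat} is a Riemann sum for \eqref{iso}. The integrand of \eqref{iso} is continuous for $x>0$, and is $O((1+x+x_2+x_3)^{-4})$. Hence the sequence $2\pi hf(t,\omega_j)$ solves \eqref{lat} up to an error which tends to $0$ in $\ell^1$, uniformly on $[0,T]$. The cubic map in \eqref{lat} is bounded on $\ell^1$ uniformly in $h$. By Gronwall's lemma, $n_j(t)-2\pi hf(t,\omega_j)\to0$ in $\ell^1$. Therefore $\bar\mu_t=f(t)\,dp$ on $[0,T]$.

\step{Step 3: condensation.} Let $g_t$ be the image of $\bar\mu_t$ under $p\mapsto|p|^2$, with total mass $M$. Set $Y_\lambda(t)=\int e^{-x/\lambda}dg_t$. By \eqref{G}, $Y_\lambda$ is non-decreasing, and so is $g_t(\{0\})$. If $f_\ini(0)>0$, then $c\lambda^{3/2}\le Y_\lambda\le M$ for $\lambda\le1$. For $x\le y\le z$, the kernel in \eqref{weak} is at least
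$$
(yz)^{-1/2}\,e^{-x/\lambda}\,e^{-(z-y)/\lambda}\big(1-e^{-(y-x)/\lambda}\big)^2 .
$$
Given $\Lambda>0$, choose $\lambda\le\min(1,\Lambda/2)$ with $Me^{-\Lambda/(2\lambda)}\le\frac c2\lambda^{3/2}$. For small $\Lambda$ we can take $\lambda\approx\Lambda/|\log\Lambda|$. At least half of $Y_\lambda$ then comes from $x\le\Lambda/2$.

Cut $[\Lambda,2\Lambda)$ into $O(\Lambda/\lambda)$ intervals of length at most $\lambda$. We keep the triples with $x\le\Lambda/2$ and with $y,z$ in the same interval. By the Cauchy--Schwarz inequality,
$$
Y_\lambda'\gtrsim\frac\lambda{\Lambda^2}\,g_t([\Lambda,2\Lambda))^2\,Y_\lambda .
$$
Thus $\int_0^\infty g_t([\Lambda,2\Lambda))^2\,dt$ is finite for each $\Lambda$, and is $O(\Lambda|\log\Lambda|^2)$ as $\Lambda\to0$. Summing over dyadic $\Lambda$, the function $t\mapsto g_t((0,R))$ belongs to $L^2(0,\infty)$ for every $R$. Since $g_t([R,\infty))\lesssim1/R$, the non-decreasing function $g_t(\{0\})$ tends to $M$.
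\end{proof}

\section{Further results}

The inverse cascade of mass also has a consequence on the unit torus. For the cubic equation, Deng, Nahmod and Yue \cite{DNY} identified $s=-\frac12$ as the critical regularity for Gaussian data. Below it, we obtain norm inflation with high probability, for data with a fixed smooth variance profile. We write $\|v\|_{H^s}^2=\sum_n\langle n\rangle^{2s}|\widehat v(n)|^2$.

\begin{theorem}
Let $-1<s<-\frac12$ and $\eta\in(0,1)$. There are a smooth radial function $f_\ini\ge0$, supported in $\{1\le|p|\le2\}$, and times $t_L\to0$, with the following property. Let $v$ solve $(i\partial_t-\frac1{2\pi}\Delta)v+|v|^2v=0$ on $[0,1]^3$, with
$$
\widehat v(0,n)=L^{-s-3/2}\sqrt{f_\ini(n/L)}\,\mathfrak g_n,\qquad n\in\mathbb Z^3 .
$$
For large $L$, with probability at least $1-\eta$, we have $\|v(0)\|_{H^s}\le\eta$ and $\|v(t_L)\|_{H^s}\ge1/\eta$.
\end{theorem}

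\begin{proof}
Take $\gamma=2+2s\in(0,1)$ and $v(t,x)=\sqrt\alpha\,L\,u(L^2t,Lx)$. Kinetic time $t$ corresponds to $t_L=\frac t2L^{2\gamma-2}\to0$, and
$$
\|v(t_L)\|_{H^s}^2=\int(L^{-2}+|p|^2)^s\,d\mu_t^L .
$$
Use two bands at $|p|^2=1+a$ and $|p|^2=2+a$, with total mass $M=\eta^2/2$, so that $\omega_0=a$. At time $0$ the integral is at most the empirical mass, which converges to $M$. By Theorem \ref{typical}, for suitable $t$ and $\eps$ and for large $L$, the integral at time $t$ is at least $(2a)^sM/2$ with probability at least $1-\eta/2$. It suffices to take $a$ small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bou} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, \emph{Geom. Funct. Anal.} 3 (1993).
\bibitem{Chen} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.
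\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010).
\bibitem{DH} Y. Deng, Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.
\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, \emph{Invent. Math.} 228 (2022).
\bibitem{DL} R. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{DG} M. Dolce, R. Grande, On the convergence rates of discrete solutions to the wave kinetic equation, arXiv:2404.14400.
\bibitem{DNPZ} S. Dyachenko, A. Newell, A. Pushkarev, V. Zakharov, Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schr\"odinger equation, \emph{Physica D} 57 (1992).
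\bibitem{EV} M. Escobedo, J. J. L. Vel\'azquez, On the theory of weak turbulence for the nonlinear Schr\"odinger equation, \emph{Mem. Amer. Math. Soc.} 238 (2015).
\bibitem{GIT} P. Germain, A. D. Ionescu, M.-B. Tran, Optimal local well-posedness theory for the kinetic wave equation, \emph{J. Funct. Anal.} 279 (2020).
\bibitem{GK} M. Guardia, V. Kaloshin, Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, Modified scattering for the cubic Schr\"odinger equation on product spaces and applications, \emph{Forum Math. Pi} 3 (2015).
\bibitem{KaV} S. Kamin, J. L. V\'azquez, Fundamental solutions and asymptotic behaviour for the $p$-Laplacian equation, \emph{Rev. Mat. Iberoamericana} 4 (1988).
\bibitem{KV} A. H. M. Kierkels, J. J. L. Vel\'azquez, On the transfer of energy towards infinity in the theory of weak turbulence for the nonlinear Schr\"odinger equation, \emph{J. Stat. Phys.} 159 (2015).
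\bibitem{Lu} X. Lu, Long time convergence of the Bose--Einstein condensation, \emph{J. Stat. Phys.} 162 (2016).
\bibitem{Naz} S. Nazarenko, \emph{Wave Turbulence}, Springer, 2011.
\bibitem{ST} G. Staffilani, M.-B. Tran, On the energy transfer towards large values of wavenumbers for solutions of 4-wave kinetic equations, arXiv:2407.18508.
\bibitem{ZLF} V. Zakharov, V. L'vov, G. Falkovich, \emph{Kolmogorov Spectra of Turbulence I}, Springer, 1992.
\end{thebibliography}

\end{document}
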